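\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\N{\mathbb N}\def\D{\mathbb D}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fk{\mathfrak k}
\def\fl{\mathfrak l}\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\ft{\mathfrak t}
\def\cE{\mathcal E}\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cY{\mathcal Y}
\def\sM{\mathscr M}\def\la{\lambda}\def\La{\Lambda}\def\de{\delta}\def\al{\alpha}\def\vp{\varphi}
\def\Hom{\operatorname{Hom}}\def\Tr{\operatorname{Tr}}\def\Re{\operatorname{Re}}\def\Ad{\operatorname{Ad}}

\title[Matrix-valued invariant differential equations]{Solvability of matrix-valued invariant differential equations on symmetric spaces}
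\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Ehrenpreis--Malgrange--Palamodov theorem for matrix-valued invariant differential operators on every Riemannian symmetric space of non-compact type. An invariant system $Du=g$ between homogeneous vector bundles has a global smooth solution if and only if $g$ satisfies the invariant compatibility conditions. This was conjectured by Olbrich and Palmirotta. Moreover, the solutions built from matrix-valued spherical functions are dense among the smooth solutions of $Du=0$.

The proof iterates one shift operator to obtain a Rodrigues type formula for all $K$-types at once. Its denominators are shifted factorials. The Chu--Vandermonde sum then gives a partition of unity, which reduces the problem to Levi subgroups and to the theorem of Kashiwara and Schmid.
\end{abstract}

\maketitle

\section{Introduction}

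Harmonic analysis on symmetric spaces is a main source of matrix-valued orthogonal polynomials satisfying differential equations, see \cite{GPT}, \cite{KvPR}, \cite{HvP}. The polynomials come from matrix-valued spherical functions. The differential operators are radial parts of invariant operators on homogeneous vector bundles. Koelink, de los R\'\i os and Rom\'an \cite{KRR} added shift operators to the example of $\mathrm{SU}(2)\times\mathrm{SU}(2)$, and obtained matrix-valued Gegenbauer polynomials together with a Rodrigues formula.

On a symmetric space the invariant operators take the place of operators with constant coefficients, and the spherical functions take the place of exponentials. In $\R^p$ the basic theorem on such systems is due to Ehrenpreis, Malgrange and Palamodov, see \cite{Ehr}, \cite[\S 7.6]{Hor}: a compatible system is solvable, and exponential polynomial solutions are dense. On a space $G/K$ of non-compact type, Helgason \cite{Hel} proved solvability of a single scalar equation, and Oshima, Saburi and Wakayama \cite{OSW} announced it for systems of scalar operators. Kashiwara and Schmid \cite{KaS}, \cite{Kas} proved it for the operators in a resolution of a Harish-Chandra module. Olbrich and Palmirotta \cite[Conj.~1]{OP} conjectured it for all invariant operators between vector bundles. They proved it for the hyperbolic plane, announced it for real hyperbolic spaces, and noted that higher rank needs new ideas.

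The purpose of this paper is to prove this conjecture in full, along with the density statement. So we study the differential operators behind the orthogonal polynomials, for all $K$-types and in every rank. The difficulty is to control all $K$-types simultaneously, and this is done with shift operators.

We first recall the mechanism in the Gegenbauer case \cite{KRR}. Label the rows of the monic polynomial $P_n^{(\nu)}$ by $m=-\ell,\dots,\ell$, and put $\la=n+\nu+\ell$. Up to additive constants the operators $D^{(\nu)}$ and $\ell E^{(\nu)}$ of \cite{KRR} have eigenvalues $-(\la^2+m^2)$ and $m\la$, which are the Casimir eigenvalues for $\mathfrak{sl}_2\times\mathfrak{sl}_2$. The raising operator satisfies
\[
P^{(\nu+1)}_{n-1}S^{(\nu)}=-\ell^{-2}(\la+\ell+\nu)\,\mathrm{diag}\bigl((\ell+\nu)^2-m^2\bigr)\,P^{(\nu)}_n ,
\]
with the same $\la$ on both sides. Iteration produces the shifted factorial $(\la+\ell+\nu)_n$, where $(x)_n=x(x+1)\cdots(x+n-1)$. It appears in the denominator of the Rodrigues formula. Its degree is linear in $n$, and its zeros lie on a half-line that does not depend on $n$.

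The hyperbolic plane shows why this matters. There the $n$-th Fourier coefficient of the Helgason transform of a compactly supported distribution is $(\la+\frac12)_n$ times an even entire function. If $a$ is divisible by $(\la+\frac12)_n$, then
\[
\vp(\la)\ \longmapsto\ a(\la)\vp(\la)+\frac{(\la+\frac12)_n}{(-\la+\frac12)_n}\,a(-\la)\vp(-\la)
\]
maps all entire functions into this space, and acts on it as multiplication by $a(\la)+a(-\la)$. So a Euclidean solution can be transported back, provided we can make $a(\la)+a(-\la)=1$ with good bounds in $n$. This is possible because $(\la+\frac12)_n$ and $(-\la+\frac12)_n$ have their zeros on opposite half-lines.

The main theorem is stated in Section \ref{sec:main}. Section \ref{sec:transform} states the Rodrigues type formula and the partition of unity on which it rests. The proofs involving shift operators are in Section \ref{sec:shift}, and the main theorem is proved in Section \ref{sec:solv}. Appendix \ref{app:PW} derives the Paley--Wiener statement that we need. Appendix \ref{app:part} contains the arguments involving scalar functions only.

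\begin{rmk}
The plan of dualising and estimating $K$-type by $K$-type is that of \cite{OP}. Cancelling the poles of intertwining operators by entire functions, and then summing over the Weyl group, is taken from Gimperlein, Kr\"otz, Kuit and Schlichtkrull \cite{GKKS}, who interpolate at one point. Iterating a shift relation goes back to Bernstein \cite{Ber}, see also Vogan and Wallach \cite{VW}. The Cohen--Macaulay property used in Section \ref{ssec:fixed} is due to Bernstein, Braverman and Gaitsgory \cite{BBG}. The theorems of Arthur, of Kashiwara and Schmid, and the Euclidean theorem are used and not reproved.
\end{rmk}

\section{Invariant differential operators and solvability}\label{sec:main}

Let $G=G'\times\R^p$, where $G'$ is a connected semisimple Lie group with finite centre. The factor $\R^p$ is needed for an induction. Let $K$ be a maximal compact subgroup, $X=G/K$ and $o=eK$. Gothic letters denote complexified Lie algebras. The centres of the enveloping algebras $\mathcal U(\fg)$ and $\mathcal U(\fg')$ are $Z$ and $Z'$. The letters $U,V$ denote finite-dimensional unitary $K$-modules.

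Let $\cE(V)$ be the space of smooth $f\colon G\to V$ with $f(gk)=k^{-1}f(g)$. Let $\cE'(V)$ be the space of compactly supported distributions with the same property, which is the dual of $\cE(V^*)$. Those supported at $o$ form the $(\fg,K)$-module $P(V)\cong\mathcal U(\fg)\otimes_{\mathcal U(\fk)}V$. The space of $G$-invariant differential operators $\cE(U)\to\cE(V)$ is
\[
\D_G(U,V)=\Hom_{\fg,K}(P(U),P(V))=\Hom_K(U,P(V)),
\]
see \cite[\S 2.1]{OP}. The transpose of $D$ is $D^t\in\D_G(V^*,U^*)$. Every finitely generated $(\fg,K)$-module is Noetherian and has a projective resolution by modules $P(V)$.

\begin{defn}
A smooth section is \emph{spherical} if it is $K$-finite and $Z$-finite.
\end{defn}

The spherical sections are the linear combinations of Eisenstein integrals, i.e.\ matrix-valued spherical functions, and their derivatives in the spectral parameter, see Section \ref{sec:transform}. For $G=\R^p$ they are the exponential polynomials.

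\begin{thm}\label{thm:main}
Let $D\in\D_G(V_1,V_0)$.

{\rm (i)} A distribution $f\in\cE'(V_0)$ lies in $D\cE'(V_1)$ if and only if it annihilates all spherical solutions of $D^tu=0$.

{\rm (ii)} The spherical solutions of $D^tu=0$ are dense in the space of all smooth solutions.

{\rm (iii)} If $P(V_2)\xrightarrow{D_2}P(V_1)\xrightarrow{D}P(V_0)$ is exact, then so are
\[
\cE'(V_2)\xrightarrow{D_2}\cE'(V_1)\xrightarrow{D}\cE'(V_0),\qquad
\cE(V_0^*)\xrightarrow{D^t}\cE(V_1^*)\xrightarrow{D_2^t}\cE(V_2^*).
\]
\end{thm}

Applying (iii) to a transpose gives Conjecture 1 of \cite{OP}.

\begin{cor}
Let $D\in\D_G(U,V)$. There is an invariant differential operator $\widetilde D$ with $\widetilde DD=0$ such that, for $g\in\cE(V)$, the equation $Du=g$ has a solution $u\in\cE(U)$ if and only if $\widetilde Dg=0$.
\end{cor}

Equivalently, $\operatorname{Ext}^i_{\fg,K}(\sM,C^\infty(G))=0$ for $i>0$ and every finitely generated $\sM$. Taking $K$-isotypic parts gives the corresponding statements for the radial matrix-valued systems. We use the following two known cases.

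\begin{thm}\label{thm:known}
Let $P(V_\bullet)$ be a resolution of $\sM$. The complex $\cE(V_\bullet^*)$ is exact in positive degrees in the following cases.

{\rm (i)} $G=G'$ and $\sM$ has finite length \cite{KaS}, \cite{Kas}, see \cite[\S 2.2]{OP}.

{\rm (ii)} $G=\R^p$. In this case the exponential polynomial solutions are dense in the kernel in degree zero \cite[Thms.~7.6.13, 7.6.14]{Hor}.
\end{thm}

\section{The spherical transform and its properties}\label{sec:transform}

Let $\fg=\fk\oplus\fp$ and $G=KAN$ be Cartan and Iwasawa decompositions, with the usual $M$, $\rho$ and Weyl group $W$. Let $\fh=\ft\oplus\fa$ be a Cartan subalgebra, with $\ft\subset\fm$ and Weyl group $W_\fg$. Then $Z=\C[\fh^*]^{W_\fg}$. The stabiliser $W_\fa$ of $\fa$ in $W_\fg$ satisfies $W_\fa/W_\fm=W$. We use the Killing form on $\fg'$ and the standard form on $\R^p$. Real parts in $\fh^*$ refer to the real span of the roots and of $(\R^p)^*$. A prime, as in $\La'$, denotes the projection on the span of the roots. A \emph{root hyperplane} in $\fa^*$ is a set $\langle\la,\beta\rangle=c$, with $\beta$ a restricted root and $c\in\C$.

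Write $g\in\kappa(g)\mathbf a(g)N$. The transform of $f\in\cE'(V)$ is
\begin{equation}\label{eq:FT}
\hat f(\la,x)=\int_G\mathbf a(g^{-1}x)^{-\la-\rho}\kappa(g^{-1}x)^{-1}f(g)\,dg
=\int_A\int_N\mathbf a^{\la+\rho}f(x\mathbf{an})\,d\mathbf n\,d\mathbf a ,
\end{equation}
for $\la\in\fa^*$ and $x\in G$. It commutes with left translations. For $\de\in\widehat K$ let $u_j$ be an orthonormal basis of its space $U_\de$. Let $n=n(\de)$ be the least integer exceeding the norm of the highest weight. The \emph{components} $f_{\de,j}$ of $f$ are defined by
\[
\hat f(\la,k)=\sum_{\de,j}f_{\de,j}(\la)\,k^{-1}u_j,\qquad k\in K,\quad f_{\de,j}(\la)\in\Hom_M(U_\de,V).
\]
For $D\in\D_G(U,V)$ we have $\widehat{Df}=\hat D\hat f$, with $\hat D$ in $\cR(U,V)=\C[\fa^*]\otimes\Hom_M(U,V)$.

A $W_\fm$-invariant function $a$ on $\fh^*$ acts on $\Hom_M(U,V)$-valued functions of $\la$. It multiplies the part belonging to $\sigma\in\widehat M$ by $a(\La_\sigma+\la)$, where $\La_\sigma\in\ft^*$ is the infinitesimal character. For $a\in Z$ this is the natural action, and $\cR(U,V)$ is finitely generated over $Z$.

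We need three standard facts, see \cite{Kna}, \cite{Wal}. They hold for Levi subgroups as well.

(a) The map $D\mapsto\hat D$ is injective, and we regard $\D_G(U,V)$ as a subspace of $\cR(U,V)$. Its leading terms are the restrictions to $\fa\cong\fa^*$ of the $K$-equivariant polynomial maps $\fp\to\Hom(U,V)$. These form a free module of finite rank over $\C[\fa]^W$ by \cite{KR}. Hence $\D_G(U,V)$ is free of finite rank over a polynomial subalgebra of $Z$ with $\dim\fa$ generators.

(b) For $\la$ outside countably many root hyperplanes, the principal series $I(\sigma,\la)$, $\sigma\in\widehat M$, are irreducible and pairwise inequivalent. By Frobenius reciprocity, an element of $\Hom_M(U,V)$ is a family of maps $\Hom_K(V,I(\sigma,\la))\to\Hom_K(U,I(\sigma,\la))$. So for such $\la$ the evaluation $\D_G(U,V)\to\Hom_M(U,V)$ is onto, by the density theorem.

(c) Conjugation by the Knapp--Stein operators gives an action of $W$ on meromorphic $\Hom_M(U,V)$-valued functions. It fixes $\D_G(U,V)$, commutes with left multiplication by each $\hat D$, and satisfies $w(a\vp)=(a\circ w^{-1})\,w\vp$. By (b) it is given by rational matrices. For generic imaginary $\la$ the Knapp--Stein operators are multiples of unitary operators, so $\|(w\vp)(w\la)\|=\|\vp(\la)\|$.

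We give the entire functions the linear topology in which a function is small if it vanishes to high order on a large finite set. By the Artin--Rees lemma, it induces on $\D_G(U,V)$ the topology defined by the ideals of finite codimension in $Z$.

\begin{defn}
An entire function $\vp\colon\fa^*\to\Hom_M(U,V)$ is \emph{$G$-admissible} if it lies in the closure of $\D_G(U,V)$. A family $(\vp_{\de,j})$ of entire functions is \emph{tame} if, for one constant $C$,
\[
\|\vp_{\de,j}(\la)\|\le C(n+|\la|)^Ce^{C|\Re\la|},\qquad n=n(\de).
\]
The same bound defines tame sequences $(a_n)_{n\ge1}$ of entire functions on $\fh^*$ or on $\C$.
\end{defn}

Admissibility is preserved by entire $W_\fg$-invariant multipliers, since these are limits of elements of $Z$.

\begin{prop}\label{prop:PW}
The map $f\mapsto(f_{\de,j})$ is a bijection from $\cE'(V)$ onto the tame families of $G$-admissible functions.
\end{prop}

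This is a form of the Paley--Wiener theorem of Arthur and Delorme, compare \cite[Thm.~1]{OP}. Appendix \ref{app:PW} derives it from Arthur's theorem.

A $K$-finite and $Z$-finite section of $V^*$ is real analytic, so it is determined by its pairing with $P(V)$, which is a continuous functional. Such functionals are finite combinations of Taylor coefficients of components. By \eqref{eq:FT} this gives the description of spherical sections in Section \ref{sec:main}. For $D\in\D_G(V_1,V_0)$, let $\cN(D)\subset\cE'(V_0)$ be the annihilator of the spherical solutions of $D^tu=0$. It follows that
\begin{equation}\label{eq:N}
f\in\cN(D)\iff\text{every $f_{\de,j}$ lies in the closure of $\hat D\,\D_G(U_\de,V_1)$.}
\end{equation}

Next let $Q=LN_Q\supset MAN$ be a proper parabolic subgroup. We write $K_L$, $\fp_L$, $W_L$, $W_\fl$ and $Z_L=\C[\fh^*]^{W_\fl}$ for the objects attached to $L$. The Radon transform
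\[
f_Q(k,l)=|\det\Ad(l)|_{\fn_Q}|^{1/2}\int_{N_Q}f(kl\mathbf n)\,d\mathbf n
\]
is a compactly supported distribution section on $K\times L/K_L$. The transform of $f_Q(k,\cdot)$ for the group $L$, at $(\la,k')$, is $\hat f(\la,kk')$. Taking $f$ supported at $o$ shows $\D_G(U,V)\subset\D_L(U,V)$. If $D_L$ denotes $D$ regarded in $\D_L(U,V)$, then $(Df)_Q=D_Lf_Q$.

Let $\Delta_Q$ be the set of roots of $\fh$ in $\fn_Q$. Put $\chi=2\sum_{\al\in\Delta_Q}\al\in\fa^*$ and $t_\al(\La)=\langle\La,\al\rangle/\langle\chi,\al\rangle$. A \emph{$Q$-product} is a polynomial $b\in Z_L$ of the first form below, with $c$ running over a finite list in $\C$. Its iterates are
\[
b=\prod_c\prod_{\al\in\Delta_Q}(t_\al-c),\qquad
b_m(\La)=\prod_{i=0}^{m-1}b(\La+i\chi)=\prod_c\prod_{\al\in\Delta_Q}(t_\al-c)_m .
\]

Fix $V$. Let $\Xi\subset\ft^*$ be the finite set of all representatives of the infinitesimal characters of the $M$-types in $V$. The set $\cY=\Xi+\fa^*$ is stable under $W_\fa$. For $W_\fl$-invariant $a$ and meromorphic $\vp$ put
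\[
\Tr_Qa=\sum_{u\in W_\fl\backslash W_\fg}a\circ u,\qquad S_Q\vp=\frac1{|W_L|}\sum_{w\in W}w\vp .
\]

\begin{lem}\label{lem:trace}
There is $\zeta_Q\in Z_L$, equal to a $Q$-product on $\cY$, with the following property. If $a$ is $W_\fl$-invariant and divisible by $\zeta_Q$, then $\Tr_Qa=|W_L|^{-1}\sum_{w\in W}a\circ w$ on $\cY$. Hence $S_Q(a\vp)=(\Tr_Qa)\vp$ for every $W$-fixed $\vp$ with values in $\Hom_M(U,V)$.
\end{lem}

The next result is the Rodrigues type formula.

\begin{thm}\label{thm:Rod}
There are a non-constant $Q$-product $b=b_Q$ and $m_0\in\N$ such that, for all $\de\in\widehat K$,
\[
b_{m_0n(\de)}\,\D_L(U_\de,V)\subset Z_L\,\D_G(U_\de,V).
\]
\end{thm}

We use the same $m_0$ for all $Q$, and write $b_{Q,m}$ for the iterates of $b_Q$.

\begin{cor}\label{cor:inv}
Let $(a_n)$ be a tame sequence of $W_\fl$-invariant functions, with $a_n$ divisible by $\zeta_Qb_{Q,m_0n}$. If $(\vp_{\de,j})$ is a tame family of $L$-admissible functions, then $(S_Q(a_{n(\de)}\vp_{\de,j}))$ is a tame family of $G$-admissible functions.
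\end{cor}

In the algebra of tame sequences on $\fh^*$, let $\mathbf J$ be the $W_\fg$-stable ideal generated by
\begin{itemize}
\item the sequences with $a_n$ divisible by $\zeta_Qb_{Q,m_0n}$ for all $n$, for some maximal $Q\supset MAN$;
\item the sequences vanishing on $W_\fg\cY$.
\end{itemize}

\begin{thm}\label{thm:part}
Assume that $G'$ is non-compact.

{\rm (i)} For every $\eta>0$ there is a $W_\fg$-invariant tame sequence $E$ with $1-E\in\mathbf J$ and
\begin{equation}\label{eq:decay}
|E_n(\La)|\le C(n+|\La|)^Ce^{C|\Re\La|}\min\bigl(1,\eta n/|\La'|\bigr)^n .
\end{equation}

{\rm (ii)} There is an ideal $I\subset Z'$ of finite codimension such that $(e^{-\varepsilon n}z)_{n\ge1}\in\mathbf J$ for all $z\in I$ and all $\varepsilon>0$.
\end{thm}

Theorem \ref{thm:part} is proved in Appendix \ref{app:part}.

\section{Shift operators}\label{sec:shift}

In this section we prove Lemma \ref{lem:trace}, Theorem \ref{thm:Rod} and Corollary \ref{cor:inv}. We first obtain Theorem \ref{thm:Rod} for a fixed $K$-module, and then iterate.

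\subsection{The trace}

\begin{proof}[Proof of Lemma \ref{lem:trace}]
Let $u\in W_\fg$, and suppose that no root in $\Delta_Q$ is orthogonal to $\fa^*\cap u\fa^*$. Choose a real $\mu$ in this space that is orthogonal to no root in $\Delta_Q$. For compatible orderings, the dominant chamber of $\fa^*$ lies in that of $\fh^*$. So the $W_\fg$-conjugate elements $\mu,u^{-1}\mu\in\fa^*$ satisfy $u^{-1}\mu=w^{-1}\mu$ for some $w\in W_\fa$. Then $uw^{-1}$ fixes $\mu$, and is therefore a product of reflections in roots of $\fl$. Thus $u\in W_\fl W_\fa$.

Let $\cY^\flat$ be the union of the sets $u\cY$ with $u\notin W_\fl W_\fa$. By the above, some $t_\al$ is constant on each of the finitely many affine spaces making up $\cY\cap\cY^\flat$. So a $Q$-product vanishes on $W_\fl\cY\cap\cY^\flat$. The Nullstellensatz and averaging over $W_\fl$ give $\zeta_Q\in Z_L$ that vanishes on $\cY^\flat$ and equals a power of this $Q$-product on $W_\fl\cY$. On $\cY$, only the cosets in $W_\fl W_\fa$ contribute to $\Tr_Qa$. These are parametrised by $W_L\backslash W$.
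\end{proof}

The proof uses root data only, so it also applies to $L$ and its minimal parabolic subgroup.

\subsection{A fixed $K$-module}\label{ssec:fixed}

Let $H\in\fa$ correspond to $\chi$. Its centraliser in $K$ is $K_L$. Put $\Delta=\prod_{\al\in\Delta_Q}t_\al$.

\begin{lem}\label{lem:cov}
Every $K_L$-equivariant polynomial map $\vp\colon\fp_L\to\Hom(U,V)$ has the form $\vp(y)=\Phi(y,H)$, with $\Phi$ a $K$-equivariant polynomial map on $\fp\times\fp$.
\end{lem}

\begin{proof}
Extend $\vp$ to $\fp$ by orthogonal projection. Then $(x,kH)\mapsto k\cdot\vp(k^{-1}x)$ is well defined on $\fp\times KH$. By the Stone--Weierstrass theorem, every $K$-finite function on the orbit $KH$ is the restriction of a polynomial. Extend the map in this way, and average over $K$.
\end{proof}

\begin{prop}\label{prop:fixed}
For every $U$ there is a $Q$-product $b$ with $b\,\D_L(U,V)\subset Z_L\D_G(U,V)$.
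\end{prop}

\begin{proof}
Omit $(U,V)$ from the notation and put $\mathscr C=\D_L/Z_L\D_G$. This is a finitely generated $Z_L$-module supported on the image of $\cY$. It suffices to show that every minimal prime $\mathfrak P$ of its support contains a $Q$-product. We may assume $\zeta_Q\Delta\notin\mathfrak P$. The variety of $\mathfrak P$ is the image of an irreducible $Y\subset\xi+\fa^*$ with $\xi\in\Xi$. We show in three steps that $Y$ is a translated root hyperplane not parallel to $\chi$. Then some $t_\al$ is constant on $Y$, and we are done.

\emph{Step 1: $Y$ contains no line parallel to $\chi$.} Let $p_i$ be basic invariants of $\fg$. They are polynomials in basic invariants of $\fl$, among which we can take $\langle H,\cdot\rangle$. The Jacobian is a non-zero multiple of $\Delta$. Cramer's rule gives
\[
\Delta(y)H=\sum_ic_i(y)\nabla p_i(y),\qquad y\in\fp_L ,
\]
where the $c_i$ are invariants of $\fl$ and the gradients are projected on $\fp$. Substitute this for $H$ in Lemma \ref{lem:cov}. It follows that a power of $\Delta$ times $\vp$ is a combination of $K$-equivariant maps on $\fp$, with invariants of $\fl$ as coefficients. By (a), some power $\Delta^s$ kills the graded module of $\mathscr C$.

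Choose elements $g_i\in\mathscr C$ lifting homogeneous generators of degrees $d_i$. Then $\Delta^sg_i=\sum_ja_{ij}g_j$ with $\deg a_{ij}<\deg\Delta^s+d_i-d_j$. So $\det(\Delta^s-(a_{ij}))$ kills $\mathscr C$, and its leading term is a power of $\Delta$. Since $\Delta(\chi)=1$, the claim follows.

\emph{Step 2: $Y$ has codimension at most one in $\xi+\fa^*$.} The algebra $Z_L$ is free over $Z$, and the form $\Tr_Q(xy/\Delta)$ is perfect \cite{Dem}. Let $e_j$ and $e_j^*$ be dual bases. If $x=\sum z_i\otimes\vp_i\in Z_L\otimes_Z\D_G$ has image zero in $\D_L$, then Lemma \ref{lem:trace} gives
\[
\zeta_Q\Delta\,x=\sum_je_j\otimes\sum_i\Tr_Q(\zeta_Qe_j^*z_i)\vp_i=\sum_je_j\otimes S_Q\Bigl(\zeta_Qe_j^*\sum_iz_i\vp_i\Bigr)=0 .
\]
So $Z_L\D_G$ and $Z_L\otimes_Z\D_G$ agree at $\mathfrak P$. By (a), both $Z_L\otimes_Z\D_G$ and $\D_L$ are Cohen--Macaulay of pure dimension $\dim\fa$. If $Y$ had codimension at least two, their depths at $\mathfrak P$ would be at least two. Then $\mathscr C_{\mathfrak P}$ would have positive depth. But it is non-zero of finite length.

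\emph{Step 3: $Y-\xi$ is a root hyperplane.} Otherwise, by Step 2, it is not covered by countably many root hyperplanes. Let $\zeta_0$ and $\Tr_0$ be as in Lemma \ref{lem:trace} for $L$ and its minimal parabolic subgroup. Choose $\La=\xi+\la\in Y$ such that $\la$ is regular, $\zeta_0(\La)\ne0$, and (b) holds at all points of $W\la$.

By Nakayama's lemma there is $p\in\C[\fa^*]^W$ with $p(\la)\ne0$ and $p\cR\subset\C[\fa^*]\D_G$. Averaging with the action (c) for $L$ gives $p\D_L\subset\C[\fa^*]^{W_L}\D_G$. Choose $q\in\C[\fa^*]$ equal to $1$ at $\la$ and to $0$ on the rest of $W_L\la$. Put $p'=\Tr_0(\zeta_0q)$. Then $p'(\La)\neq0$. For $g\in\C[\fa^*]^{W_L}$, the function $p'g$ agrees on $\cY$ with $\Tr_0(\zeta_0qg)\in Z_L$. So $p'p$ acts as an element of $Z_L$ that kills $\mathscr C$ and does not vanish at $\La$. This is a contradiction.
\end{proof}

\subsection{The Rodrigues type formula}

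\begin{proof}[Proof of Theorem \ref{thm:Rod}]
Let $\cP_G$ be the transform of $P(V)$. It consists of the $K$-finite functions $\phi(\la,k)$ with components in $\D_G(U_\de,V)$. Define $\cP_Q$ in the same way with $\D_L(U_\de,V)$. Equivalently, $\phi\in\cP_Q$ if it is $K$-finite and, for each $k$, the function $\phi(\la,kk')$ of $k'\in K_L$ is the transform of a distribution supported at the origin of $L/K_L$. So $\cP_Q$ is stable under multiplication by $K$-finite functions on $K/K_L$. It is also stable under $\la\mapsto\la+\chi$, since $\chi$ defines a positive character of $L$. We extend all $\phi$ to $G$ by $\phi(\la,k\mathbf{an})=\mathbf a^{-\la-\rho}\phi(\la,k)$.

Let $v$ be a real vector spanning the top exterior power of $\fn_Q$ in $\bigwedge\fg$. Let $F$ be the finite-dimensional $G$-module of matrix coefficients $x\mapsto\langle\omega,\Ad(x)v\otimes\Ad(x)v\rangle$. Each $\psi\in F$ is right invariant under $K_L$ and $N$, and $\psi(x\mathbf a)=\mathbf a^\chi\psi(x)$. The restriction of $F$ to $K/K_L$ contains the constants, is closed under conjugation and separates points. So the increasing spaces $F^m$ exhaust the $K$-finite functions on $K/K_L$. The shift operator
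\[
T\colon F\otimes\cP_Q\to\cP_Q,\qquad T(\psi\otimes\phi)(\la,x)=\psi(x)\,\phi(\la+\chi,x)
\]
commutes with $\fg$ and $K$. For $z\in Z_L$ it satisfies $T(\psi\otimes z\phi)=z(\cdot+\chi)\,T(\psi\otimes\phi)$.

Put $\sM_0=Z_L\cP_G$ and $\sM_{m+1}=T(F\otimes\sM_m)$. The $\fg$-module $F\otimes\cP_G$ is generated by $F\otimes V$. So Proposition \ref{prop:fixed}, with $U=F\otimes V$, gives a $Q$-product $b$ with $b\sM_1\subset\sM_0$. We may take $b$ non-constant. Applying $T$ repeatedly gives $b(\cdot+i\chi)\sM_{i+1}\subset\sM_i$, and hence
\[
b_m\sM_m\subset\sM_0 .
\]

It remains to find $m_0$ such that the $\de$-isotypic part of $\cP_Q$ lies in $\sM_{m_0n(\de)}$. By induction on the degree in $\la$, it suffices to do this for leading terms. By (a) and Lemma \ref{lem:cov}, the leading terms of $\cP_Q$ span the space $B_V$ spanned by the functions
\[
(k,y)\mapsto\psi(k)\,p(\Ad(k)y)\,k^{-1}u,\qquad y\in\fp_L,\quad\psi\in F^m,\quad p\in\C[\fp],\quad u\in V,
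\]
for all $m$. For fixed $m$ they span a space $B_V^m$ generated by leading terms of $\sM_m$. For $V=\C$ we get a finitely generated algebra $B$. The space $B_V$ is a finitely generated $B$-module, and $B^mB_V^{m'}\subset B_V^{m+m'}$.

By the theorem of Had\v ziev and Grosshans \cite{Gro}, the highest weight vectors in $B$ form a finitely generated algebra, and those in $B_V$ form a finitely generated module over it. Let the algebra generators have weights $\mu_1,\dots,\mu_s$. Apply Gordan's lemma to the monoid
\[
\Bigl\{(x,t)\in\N^s\times\N:\ \Bigl\|\sum_ix_i\mu_i\Bigr\|_\infty\le t\Bigr\},
\]
where the norm refers to a basis of the weight lattice. It shows that a monomial in the generators whose weight has norm $O(n)$ is a monomial of weight zero times $O(n)$ generators. Highest weight vectors of weight zero lie in $B^K=\C[\fp_L]^{K_L}$, which is a finite module over the leading terms of $Z_L$. So the $\de$-isotypic part of $B_V$ is generated over these leading terms by elements of $B_V^{m_0n(\de)}$, with $m_0$ independent of $\de$.
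\end{proof}

\subsection{Inverting the Radon transform}

\begin{proof}[Proof of Corollary \ref{cor:inv}]
Fix $\de,j$ and write $a_n=\zeta_Qb_{m_0n}a$. Suppose first that $a\in Z_L$ and $\vp=\vp_{\de,j}\in\D_L(U_\de,V)$. By Theorem \ref{thm:Rod}, $b_{m_0n}a\vp=\sum z_i\vp_i$ with $z_i\in Z_L$ and $\vp_i\in\D_G(U_\de,V)$. Lemma \ref{lem:trace} gives
\[
S_Q(a_n\vp)=\sum_i\Tr_Q(\zeta_Qz_i)\vp_i\in\D_G(U_\de,V).
\]
In general $a$ and $\vp$ are limits of such elements. Let $d$ be a common denominator for the action of $W$. Then $\vp\mapsto d\,S_Q\vp$ is continuous. So $d\,S_Q(a_n\vp)$ is a limit of elements of $d\,\D_G(U_\de,V)$. By Krull's intersection theorem it is divisible by $d$ at every point. The quotient $\psi=S_Q(a_n\vp)$ is therefore entire, and it is $G$-admissible.

Division by a polynomial does not change the exponential type. So $\|\psi(\la)\|\le C_\de(1+|\la|)^{C_\de}e^{r|\Re\la|}$, with $r$ independent of $\de$ and $j$. For imaginary $\la$, the isometry in (c) gives $\|\psi(\la)\|\le C(n+|\la|)^s$, with $C$ and $s\in\N$ independent of $\de$ and $j$. For real $\mu$ and a real unit vector $\omega$, apply the Phragm\'en--Lindel\"of principle in $\Re z\ge0$ to
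\[
\psi(i\mu+z\omega)\,(n+|\mu|+z)^{-s}e^{-rz}.
\]
This gives $\|\psi(\la)\|\le4^sC(n+|\la|)^se^{r|\Re\la|}$.
\end{proof}

\section{Solvability}\label{sec:solv}

We prove Theorem \ref{thm:main} by induction on the real rank of $G'$, for all $p$ simultaneously.

\subsection{The obstruction}

Let $\sM$ be a finitely generated $(\fg,K)$-module. Its $K$-isotypic parts are finitely generated over $Z$. Let $\widehat\sM$ be the product of their completions with respect to the ideals of finite codimension. The functor $\sM\mapsto\widehat\sM$ is exact. Proposition \ref{prop:PW} embeds $\cE'(V)$ in $\widehat{P(V)}$, and \eqref{eq:N} says
\[
\cN(D)=\cE'(V_0)\cap D\widehat{P(V_1)} .
\]
Let $\mathcal T_i$ be the left derived functors of $P(V)\mapsto\widehat{P(V)}/\cE'(V)$. If $D_i\colon P(V_i)\to P(V_{i-1})$ are the maps in a resolution of $\sM$, then
\begin{equation}\label{eq:T}
\mathcal T_i(\sM)\cong\cN(D_i)/D_i\cE'(V_i),\qquad i\ge1,
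\end{equation}
as $Z$-modules. We call $\sM$ \emph{acyclic} if all these spaces vanish.

Theorem \ref{thm:main}(i) is equivalent to the acyclicity of all $\sM$. Part (ii) follows from (i) by the Hahn--Banach theorem. In (iii), the kernel of $D$ on $\cE'(V_1)$ is $\cN(D_2)$ by exactness of completion, so (i) gives the first sequence. By (i), the range of $D$ is weak$^*$ closed. The closed range theorem for Fr\'echet spaces then gives the second sequence. So it suffices to prove (i).

\subsection{Reduction to Levi subgroups}

\begin{prop}\label{prop:key}
Assume Theorem \ref{thm:main} for all groups whose semisimple factor has smaller real rank. For every $D\in\D_G(V_1,V_0)$ there is an ideal $I\subset Z'$ of finite codimension with $I\,\cN(D)\subset D\cE'(V_1)$.
\end{prop}

\begin{proof}
If $G'$ is compact, such an ideal kills $\cE'(V_0)$. Otherwise use the results of Section \ref{sec:transform} with $V=V_0\oplus V_1$. Let $f\in\cN(D)$.

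\emph{Step 1.} For each maximal $Q$ there is a tame family of $L$-admissible functions $h_{\de,j}$ with $f_{\de,j}=\hat Dh_{\de,j}$.

Let $L^\circ$ be the product of the analytic subgroup of $[\fl,\fl]$ and the split centre of $L$. It acts transitively on $X_L=L/K_L$, the operator $D_L$ is invariant under it, and the induction hypothesis applies to it. Let $\psi$ be a $K$-finite function on $K$. The transform of $f_\psi=\int_Kf_Q(k,\cdot)\psi(k)\,dk$ is a finite sum of terms $f_{\de,j}(\la)k'^{-1}u$. Since $\D_G\subset\D_{L^\circ}$, \eqref{eq:N} gives $f_\psi\in\cN(D_L)$. By induction, $f_\psi$ is in the range of $D_L$. Expanding in Fourier series on $K$, we see that $f_Q$ annihilates all smooth solutions of $D_L^tu=0$ on $K\times X_L$.

Now use a partition of unity on $K$ subordinate to coordinate charts, and the induction hypothesis for $L^\circ\times\R^{\dim K}$. After multiplying the local solutions by cut-off functions on $K$ and adding, we get $f_Q=D_Lh$ with $h$ a compactly supported distribution on $K\times X_L$. By averaging, $h$ may be taken invariant under $(k,l)\mapsto(kk'^{-1},k'l)$ for $k'\in K_L$. Then
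\[
u\mapsto\dim U_\de\int_Kh(k,\cdot)\,\langle ku,u_j\rangle\,dk
\]
is a $K_L$-map from $U_\de$ to compactly supported distributions on $X_L$. Let $h_{\de,j}(\la)$ be its transform at $(\la,e)$. This family is tame because $h$ has compact support and finite order. It is $L$-admissible by the analyticity argument at the start of Appendix \ref{app:PW}, and $\hat Dh_{\de,j}=f_{\de,j}$.

\emph{Step 2.} If $a\in\mathbf J$ is $W_\fg$-invariant, then the distribution $af$ with components $a_{n(\de)}f_{\de,j}$ lies in $D\cE'(V_1)$.

Write $a$ in terms of the generators of $\mathbf J$ and average over $W_\fg$. On $\cY$ we get $a=\sum_Q\Tr_Qa^Q$, with each $a^Q$ as in Corollary \ref{cor:inv}. By that corollary and Proposition \ref{prop:PW}, the functions $S_Q(a^Q_nh_{\de,j})$ are the components of some $g^Q\in\cE'(V_1)$. Admissible functions are $W$-fixed, so (c) and Lemma \ref{lem:trace} give
\[
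\hat D\,S_Q(a_n^Qh_{\de,j})=S_Q(a^Q_nf_{\de,j})=(\Tr_Qa_n^Q)f_{\de,j}.
\]
Hence $af=D\sum_Qg^Q$.

\emph{Step 3.} The Iwasawa projections are real analytic. So for $g$ near the support of $f$, the kernel in \eqref{eq:FT} extends holomorphically in $x\in K$ to a fixed neighbourhood of $K$ in its complexification. The $\R^p$-part of $\mathbf a(g^{-1}x)$ does not depend on $x$. Cauchy's estimates give constants $c,C>0$, depending on $f$, with
\[
\|f_{\de,j}(\la)\|\le C(1+|\la|)^Ce^{C|\Re\la|}\,e^{C|\la'|-2cn}.
\]
Take $E$ from Theorem \ref{thm:part}(i) with $\eta=ce^{-c}/C$. If $|\la'|\le cn/C$, then the last factor above is at most $e^{-cn}$. If $|\la'|\ge cn/C$, then the last factor in \eqref{eq:decay} is at most $e^{-cn}$, and we use that $(f_{\de,j})$ is tame. So $(e^{cn}E_nf_{\de,j})$ is a tame admissible family. It defines a distribution $f^\sharp$, which lies in $\cN(D)$ by \eqref{eq:N}.

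Let $I$ be the ideal of Theorem \ref{thm:part}(ii), which does not depend on $f$. For $z\in I$,
\[
zf=z(1-E)\,f+(e^{-cn}z)\,f^\sharp .
\]
Both terms lie in $D\cE'(V_1)$ by Step 2.
\end{proof}

\subsection{Reduction to modules of finite length}

\begin{lem}\label{lem:base}
Let $\pi$ be an irreducible $(\fg',K)$-module, and let $\mathscr F$ be a finitely generated module over the algebra of constant coefficient operators on $\R^p$. Then $\pi\otimes\mathscr F$ is acyclic.
\end{lem}

\begin{proof}
Take the tensor product of resolutions of $\pi$ and $\mathscr F$. The complex $\cE(V_\bullet^*)$ is then the completed tensor product of the two complexes of nuclear Fr\'echet spaces in Theorem \ref{thm:known}. By the K\"unneth theorem it is exact in positive degrees, and its kernel in degree zero is the completed tensor product of the two solution spaces.

In the first solution space the $K$-finite vectors are dense, and they are $Z'$-finite. In the second the exponential polynomials are dense. So the spherical solutions are dense. By duality, $\cE'(V_\bullet)$ is exact in positive degrees and $D_1\cE'(V_1)=\cN(D_1)$. For $i\ge2$ we have $\cN(D_i)\subset\ker D_{i-1}=D_i\cE'(V_i)$.
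\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that some module is not acyclic. Since it is Noetherian, it has a quotient $\sM$ that is not acyclic, while all proper quotients of $\sM$ are. Fix $i\ge1$ with $\mathcal T_i(\sM)\ne0$. By the long exact sequence, every non-zero submodule $\sM'\subset\sM$ induces an isomorphism $\mathcal T_i(\sM')\to\mathcal T_i(\sM)$. Applying this to a direct sum shows that any two non-zero submodules intersect non-trivially.

By Proposition \ref{prop:key} and \eqref{eq:T}, an ideal $I\subset Z'$ of finite codimension kills $\mathcal T_i(\sM)$. Let $z\in I$. For large $s$ we have $\ker z^s\cap z^s\sM=0$, so $z$ is injective or nilpotent on $\sM$. If it were injective, it would induce an automorphism of $\mathcal T_i(\sM)$, which is impossible. So a power of $I$ kills $\sM$.

Every vector of $\sM$ therefore generates a $(\fg',K)$-module of finite length, and $\sM$ contains an irreducible one, $\pi$. By Schur's lemma, the $\fg$-submodule generated by $\pi$ has the form $\pi\otimes\mathscr F$. It is acyclic by Lemma \ref{lem:base}. Hence $\mathcal T_i(\sM)=0$, a contradiction.
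\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:PW}}\label{app:PW}

The components of a distribution are tame by \eqref{eq:FT}. A continuous functional, applied to $f_{\de,j}$, is the pairing of $f$ with a real analytic section. If the functional vanishes on $\D_G(U_\de,V)$, this section has zero Taylor series at $o$, so it is zero. Hence the components are admissible. The same argument shows that admissibility is equivalent to the Arthur--Campoli relations, compare \cite{BSo}.

Arthur's theorem \cite{Art}, see \cite[Thm.~3.3]{BS}, now reads as follows. Fix $U$, $V$ and $r>0$. The transform at $x=e$ is a topological isomorphism between
\begin{itemize}
\item the $K$-maps from $U$ to the smooth sections of $V$ supported in the ball of radius $r$;
\item the admissible $\vp$ with $\sup_\la(1+|\la|)^se^{-r|\Re\la|}\|\vp(\la)\|<\infty$ for all $s$.
\end{itemize}
Injectivity on $\cE'(V)$ follows by smoothing.

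We need a bound that is uniform in $U$. Let $f$ be smooth and supported in the ball of radius $r$. Then $\Psi(x)=\int_Gf(gx)f(g)^*\,dg$ is a $K$-map from $V$ to sections of $V$ supported in the ball of radius $2r$. Its transform is $\int_K\hat f(\la,k)\hat f(-\bar\la,k)^*\,dk$. Since $\|f\|_{L^2}^2=\operatorname{tr}\Psi(e)$, Arthur's theorem for the pair $(V,V)$ gives $C$ and $s$, depending only on $V$ and $r$, with
\begin{equation}\label{eq:L2}
\|f\|_{L^2}\le C\sup_\la\,(1+|\la|)^se^{-r|\Re\la|}\,\|\hat f(\la,\cdot)\|_{L^2(K)} .
\end{equation}

Let $(\vp_{\de,j})$ be tame and admissible. A compactly supported radial parametrix for a high power of the Euclidean Laplacian gives
\[
1=\omega_0(\La)+\langle\La,\La\rangle^q\omega_1(\La),\qquad|\omega_i(\La)|\le C(1+|\La|)^{-q'}e^{|\Re\La|},
\]
with $\omega_i$ entire and $W_\fg$-invariant, and $q'$ as large as we wish. Let $\omega$ be the transform of a radial mollifier supported in the unit ball. For $0<\varepsilon<1$, Arthur's theorem applies to $\omega(\varepsilon\,\cdot)\,\omega_i\vp_{\de,j}$. It gives smooth sections supported in one fixed ball. By \eqref{eq:L2}, their $L^2$-norms are bounded by a fixed polynomial in $n(\de)$ once $q'$ is large.

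Let $\varepsilon\to0$ and take weak limits. The resulting series over $\de,j$ converges in $\cE'(V)$, as one sees by applying powers of the Casimir operator of $K$ to a test section. We obtain $f_i\in\cE'(V)$ with components $\omega_i\vp_{\de,j}$. Then $f_0+\langle\La,\La\rangle^qf_1$ has components $\vp_{\de,j}$. \qed

\section{Proof of the partition of unity}\label{app:part}

\begin{lem}\label{lem:onevar}
For $\eta>0$ there is a tame sequence $(e_n)$ on $\C$ such that $1-e_n(t)$ is divisible by $(t)_{m_0n}$ and the sequence $(t/\eta n)^ne_n(t)$ is tame.
\end{lem}

\begin{proof}
Put $s(t)=\sinh(t)/t$, $\kappa=2/\eta$ and $h=s(\kappa t/n)^2$. Define
\[
g_n(t)=\sum_{i=n}^{2n}\binom{2n}{i}h^i(1-h)^{2n-i}.
\]
This function has exponential type at most $4\kappa$, and $1-g_n$ is divisible by $t^{2n}$. For imaginary $t$ we have $0\le h\le1$, $h\le|n/\kappa t|^2$ and $1-h\le|\kappa t/n|^2$. Hence $0\le g_n\le\min(1,(4h)^n)$ and $1-g_n\le(4(1-h))^n$ there. The Phragm\'en--Lindel\"of principle gives, on all of $\C$,
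\[
|g_n(t)|\le e^{4\kappa|\Re t|}\min(1,\eta n/|t|)^{2n},\qquad
|1-g_n(t)|\le e^{4\kappa|\Re t|}(2\kappa|t|/n)^{2n}.
\]
For $\gamma>0$ and $x\geq0$ we have $x\le e^{-\gamma/2}\exp(e^{\gamma/2}x)$. So $|1-g_n(-j)|\le e^{-\gamma n+C_\gamma j}$ for $j\ge0$, with $C_\gamma$ independent of $n$ and $j$.

Put $m=m_0n$, and let $L_j$ be the Lagrange polynomial for the node $-j$ among $0,-1,\dots,1-m$. Set
\[
e_n(t)=g_n(t)+\sum_{j=0}^{m-1}\bigl(1-g_n(-j)\bigr)\,e^{-C_\gamma(t+j)}L_j(t)\,\frac{s(t/m)^{2m}}{s(j/m)^{2m}} .
\]
Then $e_n(-j)=1$ for $0\le j<m$. We have $|L_j(t)|\le(2e)^m(1+|t|/m)^m$, $|s(t)|\le2e^{|\Re t|}/(1+|t|)$ and $s(j/m)\ge1$. So the sum is at most
\[
m(8e)^me^{-\gamma n}e^{(C_\gamma+2)|\Re t|}(1+|t|/m)^{-m}.
\]
Both tameness statements follow for $\gamma$ large in terms of $m_0$ and $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:part}]
Fix $\xi\in\Xi$. Let $\mathbf J_\xi$ be the sum of $\mathbf J$ and the ideal of tame sequences vanishing on $\xi+\fa^*$. For maximal $Q$, let $\tilde b_Q$ be the $Q$-product that equals $\zeta_Q$ on $\cY$. For $w\in W_\fa$, let $\mathcal L(Q,w)$ be the list of affine factors $t_\al\circ w-c$ of $(\tilde b_Qb_Q)\circ w$. Division by a fixed polynomial preserves tameness, so modulo sequences vanishing on $\cY$ we can replace $\tilde b_Q$ by $\zeta_Q$. Thus, for tame $a$,
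\begin{equation}\label{eq:inJ}
\prod_{\ell\in\mathcal L(Q,w)}(\ell)_{m_0n}\ \text{ divides }a_n\text{ for all }n\quad\Longrightarrow\quad a\in\mathbf J_\xi .
\end{equation}

\emph{Step 1: a cut-off.} Let $x_i$ be real affine coordinates on $\ft^*$ vanishing at $\xi$. With $e_n$ from Lemma \ref{lem:onevar} for a parameter $\eta_0$, put
\[
E^\xi_n=\prod_ie_n(x_i)\ \prod_{(Q,w)}\Bigl(1-\prod_{\ell\in\mathcal L(Q,w)}\bigl(1-e_n(\ell)\bigr)\Bigr).
\]
This sequence is tame, and $1-E^\xi\in\mathbf J_\xi$ by \eqref{eq:inJ}.

Given $\la\in\fa^*$, choose $w$ moving the larger of the real and imaginary parts of $\la'$ into the dominant chamber. Let $Q$ belong to the simple root that is largest on it. Then $|\langle w\la,\beta\rangle|\ge c|\la'|$ for all restricted roots $\beta$ in $\fn_Q$, with a fixed $c>0$. So, with other fixed constants, every $\La\in\fh^*$ satisfies one of the following:
\begin{itemize}
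\item $|x_i(\La)|\ge c|\La'|-C$ for some $i$;
\item $|\ell(\La)|\ge c|\La'|-C$ for all $\ell$ in some list $\mathcal L(Q,w)$.
\end{itemize}
Hence $E^\xi$ satisfies \eqref{eq:decay} for any prescribed $\eta$, if $\eta_0$ is small enough.

\emph{Step 2: a polynomial identity.} Put $\Pi_n(r)=\prod_{j=1}^n(1+r/j)$. Let $\mathbf P$ be the algebra of sequences of polynomials in $\La'$ with $|p_n(\La)|\le(2n\,\Pi_n(|\La'|))^C$ for some $C$. Let $\mathbf P_\ell$ be the ideal of sequences with $p_n$ divisible by $(\ell)_{m_0n}$. In this step we compute modulo sequences vanishing on $\xi+\fa^*$.

Select one function from each list, and call these $\ell_1,\dots,\ell_s$. On $\fa^*$ their linear parts are positive rational multiples of restricted roots $\beta_1,\dots,\beta_s$. The real $\mu=\mu'$ with all $\langle\mu,\beta_j\rangle\le0$ form a union of closed faces of Weyl chambers. This cone contains no edge, since every edge is spanned by $w^{-1}\chi$ for some $(Q,w)$, and the corresponding selected root is positive on it. So the cone is zero. Hence the $\beta_j$ span the same space as the restricted roots, and $\sum r_j\ell_j$ is constant on $\xi+\fa^*$ for suitable positive integers $r_j$.

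Fix $i$ and a large $d\in\N$. Let $y_1,\dots,y_R$ list each $\ell_j$ exactly $r_j$ times, with $\ell_i$ replaced by $\ell_i+d$. Their sum is a constant $c$ on $\xi+\fa^*$, with $\Re c\ge1$. For $q=Rm_0n$ the Chu--Vandermonde sum gives
\[
1=\frac{q!}{(c)_q}\sum_{k_1+\dots+k_R=q}\ \prod_{j=1}^R\frac{(y_j)_{k_j}}{k_j!}.
\]
Here $|q!/(c)_q|\le1$, $|(y)_k|/k!\le\Pi_k(|y|)$, and there are at most $(q+1)^R$ terms. So every subsum belongs to $\mathbf P$. In each term some $k_j\ge m_0n$. Multiplying by $(\ell_i)_d$ and using $(\ell_i)_d(\ell_i+d)_k=(\ell_i)_{d+k}$, we find $(\ell_i)_d\in\sum_j\mathbf P_{\ell_j}$. As $i$ is arbitrary, $\sum_j\mathbf P_{\ell_j}$ contains the constant sequences from an ideal of finite codimension in the polynomials in $\La'$.

Take the product of these sums over all selections. Each term of the expanded product contains, for some $(Q,w)$, a factor $\mathbf P_\ell$ for every entry of $\mathcal L(Q,w)$. Indeed, otherwise we could select a missing entry from each list, and this selection could not contribute a factor. So there is an ideal $I_0\subset Z'$ of finite codimension, which we take independent of $\xi$, with
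\begin{equation}\label{eq:Bez}
I_0\subset\sum_{(Q,w)}\ \prod_{\ell\in\mathcal L(Q,w)}\mathbf P_\ell\qquad\text{on }\xi+\fa^* .
\end{equation}

\emph{Step 3: combining the two.} We have $\Pi_n(nx)\le e^{n\theta(x)}$, where $\theta(x)=\int_0^1\log(1+x/u)\,du$. This function is increasing, $\theta(0+)=0$ and $\theta(x)\le1+\log(1+x)$. Considering $x\le\sqrt\eta$ and $x\ge\sqrt\eta$ separately gives, for small $\eta$,
\[
\Pi_n(r)\min(1,\eta n/r)^n\le e^{n\theta(\sqrt\eta)},\qquad r>0 .
\]
Let $z\in I_0$ and $\varepsilon>0$. Let $C\in\N$ be an exponent in the definition of $\mathbf P$ for the finitely many terms $p$ of $z$ in \eqref{eq:Bez}. For $\eta$ small enough, each $e^{-\varepsilon n}(E^\xi)^Cp$ is tame, and so lies in $\mathbf J_\xi$ by \eqref{eq:inJ}. Since $1-(E^\xi)^C\in\mathbf J_\xi$, we obtain $e^{-\varepsilon n}z\in\mathbf J_\xi$.

Finally, if $a^\xi\in\mathbf J_\xi$ for all $\xi\in\Xi$, then $\prod_{\xi}\prod_{u\in W_\fg}a^\xi\circ u\in\mathbf J$, because the term with no factor from $\mathbf J$ vanishes on $W_\fg\cY$. Defining $E$ by $1-E=\prod_{\xi,u}(1-E^\xi\circ u)$ proves (i). Taking $a^\xi=e^{-\varepsilon n}z$ proves (ii) for the ideal generated by the powers $z^{|\Xi|\,|W_\fg|}$, $z\in I_0$. This ideal has finite codimension.
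\end{proof}

\end{document}
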